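\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PR}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Tube estimates without a H\"ormander condition:\\
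a quantitative support theorem for degenerate diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We study diffusions in $\R^n$ whose diffusion matrix is only assumed to be
non-negative, and need not have a smooth square root. If the coefficients are
real analytic, we make no non-degeneracy assumption. If they are merely smooth,
we ask that the control distance be H\"older continuous. We prove that the
probability of a tube around an arbitrary continuous path, and more generally
of an arbitrary set of paths, is governed from above and from below by the value
of a deterministic steering game. This is a quantitative form of the
Stroock--Varadhan support theorem. It yields a comparison theorem for diffusions
with comparable generators, and an explicit formula for locally controllable
systems. The proof rests on a scaling theorem for general degenerate operators
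with drift. For all operators with H\"older control distance we also obtain a
Gaussian upper bound for the density, a near-diagonal lower bound and a scale
invariant Harnack inequality.
\end{abstract}

\noindent{\small\emph{Keywords}: Support theorem, tube estimates, density
estimates, degenerate diffusions, control distance}

\tableofcontents

\section{Introduction}

Let $X$ be the diffusion in $\R^n$ which starts from $x_0$ and has generator
\begin{equation}\label{gen}
L=\tfrac12\dv(a\nabla)+b\cdot\nabla ,
\end{equation}
where $a$ is a smooth field of non-negative symmetric matrices. The support
theorem of Stroock and Varadhan (\cite{SV1}, \cite{SV2}) tells us which tubes
$X$ can follow with positive probability: those which contain a skeleton, that
is, a trajectory of the associated control system. The theorem needs no
non-degeneracy, but it gives no information on the size of the probability.
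Our aim is to determine this size, in a comparable generality.

Quantitative results are available under specific non-degeneracy assumptions.
Bally, Fern\'andez and Meda \cite{BFM} treat locally elliptic processes. The
strong H\"ormander condition with one bracket is considered in \cite{BC} and
\cite{BCP}. Our starting point is the work of Pigato \cite{P}, where the drift
takes part in the bracket condition. It concerns a planar diffusion driven by
one Brownian motion, under an additional geometric assumption, and it points out
the difficulty of going to higher dimension. For triangular systems with an
elliptic block, Huang, Zhang and Zimmer \cite{HZZ} have recently computed the
Onsager--Machlup functional. In these works the centre of the tube has finite
energy, and the logarithm of the probability of a tube of radius $\ve$ has the
order of $T/\ve^2$ plus this energy.

The situation is similar for densities. Two-sided bounds are known for sums of
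squares whose drift is controlled by the diffusion fields (\cite{KS3}), and for
particular structures of the drift (\cite{BP}, \cite{DM}, \cite{CMP}). Ben Arous
and L\'eandre \cite{BAL} showed that a general drift can change the picture
completely. For matrices $a$ which do not come from smooth vector fields,
Oleinik and Radkevich \cite{OR} proved hypoellipticity, while the scale invariant
theory (\cite{FP}, \cite{FSC}, \cite{KS88}) was developed for symmetric operators.

Three obstacles appear in general. The formula ``$T/\ve^2$ plus energy'' is
false, because the noise may push the process to a side from which it cannot
return (Example \ref{ex:square}). The square root of $a$ is only Lipschitz, so
that stochastic Taylor expansions and higher order Malliavin calculus are not
available. Finally, without a bracket condition there may be no density to
estimate.

We replace the energy with the value of a game. A controller follows skeletons of
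bounded energy, and after each of them an adversary slightly displaces the
endpoint. Let $N(D)$ be the number of rounds that the controller needs in order
to cross a region $D$ of space-time. The diffusion stays in $D$ with probability
at least $e^{-CN(D)}$. The substance of our main result, Theorem \ref{main}, is
the converse: the tube of radius $\delta$ around the \emph{sample path} can be
crossed in a number of rounds which is of order $1+T/\delta^2$ and has an
exponential tail. Thus $N$ acts as a rate function in a large deviation principle
which is not asymptotic and involves no small noise. This holds for every real
analytic generator. It also holds for smooth generators under a condition which
covers the weak H\"ormander condition of any order and in any dimension. To our
knowledge, no two-sided tube estimate was known for general analytic generators,
and the density estimates of Theorem \ref{density} were not known for general
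matrices $a$ in the presence of a drift.

The proof has two parts. The first is a scaling theorem: at every point and at
every small scale there are coordinates, possibly on a submanifold, in which the
generator belongs to a compact family of hypoelliptic operators. For vector
fields this goes back to Nagel, Stein and Wainger \cite{NSW}; see Street
\cite{St} for analytic fields without a bracket condition. We borrow from
Fefferman and Phong \cite{FP} the idea of rescaling in finitely many stages, and
we combine it with Nagano's theorem and a Noetherian argument. The second part is
a concatenation. Chains of short steps are the usual way to obtain lower bounds
(\cite{BFM}, \cite{BP}, \cite{P}). Here we extract such a chain from the sample
path, on a random time grid, and this gives the upper bound.

Section \ref{sec:res} contains the statements and some examples. The scaling
theorem is proved in Section \ref{sec:scal}, and the short time estimates in
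Section \ref{sec:short}. They are concatenated in Section \ref{sec:tube}.
Section \ref{sec:dens} deals with the density.

\section{Notations and results}\label{sec:res}

\subsection{Notations}

The coefficients $a,b$ are smooth and bounded together with all their
derivatives. The tube estimates are local, so unbounded coefficients may be cut
off. The matrix $\sigma=a^{1/2}$ is Lipschitz (\cite[Theorem 5.2.3]{SVb}), hence
the martingale problem for $L$ is well posed. A Stratonovich equation
$dX=\sum_iV_i(X)\circ dW^i+V_0(X)dt$ corresponds to $a=\sum_i V_iV_i^T$ and
$b=V_0-\frac12\sum_i(\dv V_i)V_i$.

Points of space-time are written $z=(t,x)$. We set $z_0=(0,x_0)$, $Z_t=(t,X_t)$,
$Y_0=\partial_t+b\cdot\nabla$ and
\[
|v|_a=\inf\{|\phi|:\sigma\phi=v\}=\sup\{v\cdot e:\ e\cdot ae\le1\}\in[0,\infty].
\]
A \emph{skeleton} is a solution of $\dot x=b(x)+\sigma(x)\phi$ with
$\phi\in L^2$. We identify it with its graph. Its \emph{energy} is
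$\int|\dot x-b(x)|_a^2dt$, and $\cE(z,z')\in[0,\infty]$ is the least energy of a
skeleton from $z$ to $z'$.

A curve in space-time with velocity $\vartheta Y_0+(0,v)$, where $\vartheta$ may
have either sign, has \emph{length}
\[
\int|v|_a+\Big(\int|\vartheta|\Big)^{1/2}.
\]
The \emph{control distance} $d(z,z')\in[0,\infty]$ is the least length of a curve
from $z$ to $z'$. By weak compactness of the controls, $\cE$ and $d$ are attained
when finite and are lower semicontinuous. We have $|z-z'|\le Cd(z,z')$ when
$d(z,z')\le1$. We write $B(z,r)=\{z':d(z,z')<r\}$, and $S(z,r)$ for the set of
points of $B(z,r)$ which have the same time as $z$.

The tubes around a continuous path $\gamma:[0,T]\to\R^n$, in the control distance
and in the Euclidean distance, are
\[
\cT_\ve(\gamma)=\bigcup_{0\le t\le T}S((t,\gamma_t),\ve),\qquad
\cT^e_\ve(\gamma)=\{(t,x):0\le t\le T,\ |x-\gamma_t|<\ve\}.
\]
For a Borel set $D\subset[0,T]\times\R^n$ we put
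$P(D)=\PR(Z_t\in D\text{ for all }t\le T)$. The constants $c,C>0$ may change from
line to line.

\subsection{Tube estimate}

We fix a closed set $K\subset\R^n$ containing $x_0$ and assume \emph{one} of the
following.
\begin{itemize}
\item[\bf A1] $K$ is compact and $a,b$ are real analytic in a neighborhood of $K$.
\item[\bf A2] There are $\alpha\in(0,1]$ and $C$ such that
$d(z,z')\le C|z-z'|^\alpha$ whenever $z\in\R\times K$ and $|z-z'|\le1/C$.
\end{itemize}
Assumption {\bf A1} contains no non-degeneracy. Assumption {\bf A2} is the ball
condition of \cite{FP}, with the drift included. By \cite[Proposition 1.1]{NSW}
it holds if $Y_0$ and finitely many fields $V_i\in C_b^\infty$ with $|V_i|_a$
bounded satisfy H\"ormander's condition in $\R^{1+n}$, uniformly over $K$. The
$V_i$ may be the diffusion fields of a Stratonovich equation, which gives the
weak H\"ormander condition, or the columns of $a$, as in \cite{OR}.

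\begin{definition}\label{game}
Let $D\subset[0,T]\times\R^n$ and $\kappa\in(0,1)$. The \emph{steering game}
starts at $z_0$. A round from the position $(t,x)$ consists of two moves.
\begin{itemize}
\item The controller chooses $r\in(0,1]$ with $t+r^2\le T$, and a skeleton from
$(t,x)$ of duration $r^2$ and energy at most $1/\kappa$, such that
$S(z,\kappa r)\subset D$ for every point $z$ of the skeleton.
\item The adversary chooses the next position in $S(z',\kappa r)$, where $z'$ is
the endpoint of the skeleton.
\end{itemize}
We denote by $N(D)\in\{1,2,\dots,\infty\}$ the least $N$ such that the controller
can reach time $T$ in at most $N$ rounds, whatever the adversary does.
\end{definition}

The number $N(D)$ depends only on the control system, and it decreases when $D$
grows. Since the adversary may decline to move, if $N(D)<\infty$ then $D$
contains a skeleton on $[0,T]$ from $z_0$ of energy at most $N(D)/\kappa$.

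\begin{theorem}\label{main}
Suppose {\bf A1} or {\bf A2}. There is $\kappa_0>0$, and for each
$\kappa\le\kappa_0$ there is $C$, such that the following holds for all $T>0$ and
$x_0\in K$.
\begin{enumerate}
\item[(1)] For every Borel set $D\subset[0,T]\times K$,
\[
P(D)\ge e^{-CN(D)}.
\]
\item[(2)] For every $\delta\in(0,1]$ there is a random variable $\cN$ with
\[
\E\,e^{\cN/C}\le e^{C(1+T/\delta^2)}
\]
such that, almost surely on the event that $X_t\in K$ for all $t\le T$,
\[
N(\cT_\delta(X))\le\cN\qquad\text{and}\qquad\cE(z_0,Z_T)\le C\cN .
\]
\end{enumerate}
\end{theorem}

From now on $\kappa\le\kappa_0$. For a Borel set $A$ of continuous paths, let
$A^\delta$ be the set of paths whose graph lies in $\cT_\delta(\gamma)$ for some
$\gamma\in A$, and let $I_\delta(A)=\inf_{\gamma\in A}N(\cT_\delta(\gamma))$.

\begin{corollary}\label{ldp}
Suppose {\bf A1} or {\bf A2}. Let $\delta\in(0,1]$, and let $A$ be a Borel set of
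paths with $\cT_\delta(\gamma)\subset[0,T]\times K$ for all $\gamma\in A$. Then
\begin{equation}\label{eq:ldp}
\PR(X\in A)\le e^{-I_\delta(A)/C+C(1+T/\delta^2)},\qquad
\PR(X\in A^\delta)\ge e^{-CI_\delta(A)} .
\end{equation}
Let $X'$ be a second diffusion from $x_0$ which satisfies {\bf A1} or {\bf A2}
on $K$. If $\Lambda^{-1}a\le a'\le\Lambda a$ and $|b'-b|_a\le\Lambda$ for some
$\Lambda$, then
\begin{equation}\label{eq:comp}
\PR(X'\in A^\delta)\ge e^{-C(1+T/\delta^2)}\,\PR(X\in A)^C .
\end{equation}
The constant $C$ does not depend on $A,T,\delta$ or $x_0$.
\end{corollary}

The laws compared in \eqref{eq:comp} are in general mutually singular.

For tubes, the error term $T/\delta^2$ disappears as soon as the noise does not
vanish. Moreover, the game can be solved under the following condition of local
controllability.
\begin{itemize}
\item[\bf A3] There is $C_*$ such that $\cE(z,z')\le C_*$ whenever
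$z=(t,x)$, $z'=(t',x')$, $x\in K$, $0<t'-t\le1/C_*$ and $d(z,z')\le3\sqrt{t'-t}$.
\end{itemize}

\begin{theorem}\label{tubes}
Suppose {\bf A1} or {\bf A2}, and $\inf_K\tr a>0$. Let $D_\ve$ stand either for
$\cT_\ve(\gamma)$ or for $\cT^e_\ve(\gamma)$, and let $\cE_\ve(\gamma)$ be the
infimum of the energies of the skeletons on $[0,T]$ which start at $z_0$ and lie
in $D_\ve$. There are $\ve_0,C>0$ such that, for every $T>0$, every continuous
path $\gamma$ and every $\ve\le\ve_0$ with $D_\ve\subset[0,T]\times K$,
\begin{equation}\label{eq:tube}
e^{-CN(D_\ve)}\le P(D_\ve)\le Ce^{-N(D_{2\ve})/C}
\end{equation}
and
\begin{equation}\label{eq:up}
P(D_\ve)\le C\exp\Big(-\frac1C\Big(\frac T{\ve^2}+\cE_{2\ve}(\gamma)\Big)\Big).
\end{equation}
If {\bf A3} also holds, then
\begin{equation}\label{eq:low}
P(D_\ve)\ge\frac1C\exp\Big(-C\Big(\frac T{\ve^2}+\cE_{\ve/2}(\gamma)\Big)\Big).
\end{equation}
\end{theorem}

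Estimates \eqref{eq:up} and \eqref{eq:low} are the nonlinear counterpart of the
bounds of Kuelbs, Li and Linde \cite{KLL} for shifted balls of a Gaussian measure.

\subsection{Density estimate}

Let $\cV(x,r)$ be the $n$-dimensional Lebesgue measure of $S((0,x),r)$.

\begin{theorem}\label{density}
Suppose {\bf A2} with $K=\R^n$. Then $X$ has a smooth transition density
$p_t(x,y)$. Write $z=(0,x)$ and $z'=(t,y)$.
\begin{enumerate}
\item[(1)] There is $C$ such that, for all $x,y$ and $0<t\le1/C$,
\[
p_t(x,y)\le\frac{C}{\sqrt{\cV(x,\sqrt t)\,\cV(y,\sqrt t)}}
\exp\Big(-\frac{\cE(z,z')}C\Big).
\]
\item[(2)] For each $\eta\in(0,1)$ there is $C_\eta$ with the following property.
If $0<t\le1/C_\eta$ and $\cE(z,\cdot)\le1/\eta$ on $B(z',\eta\sqrt t)$, then
\[
p_t(x,y)\ge\frac1{C_\eta\cV(x,\sqrt t)},
\]
and $f(z')\le C_\eta f(z)$ for every non-negative solution of
$(\partial_t+L)f=0$ in $B(z,C_\eta\sqrt t)$.
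\end{enumerate}
\end{theorem}

The hypothesis in (2) says that $z'$ is well inside the reachable set. A
hypothesis of this kind is needed, since the density vanishes outside that set.

\subsection{Examples and comments}

\begin{example}
If $|b|_a$ is bounded, in particular if $L$ is symmetric, then {\bf A3} holds.
Indeed, let $r=\sqrt{t'-t}\le1$. The spatial projection of a curve of length at
most $3r$ satisfies $\int|\dot x|_a\le Cr$. Run at constant speed in time $r^2$,
it is a skeleton of bounded energy.

Take for instance $b=0$, $T=1$, and a path from $x_0$ in the interior of $K$ with
$d((0,\gamma_s),(0,\gamma_t))\asymp|t-s|^H$, where $0<H\le1$. Interpolating by
geodesics on a grid of mesh $(c\ve)^{1/H}$ gives
$\cE_\ve(\gamma)\le C\ve^{2-2/H}$. The Cauchy--Schwarz inequality on a grid of
mesh $(C\ve)^{1/H}$ gives the opposite bound. Under the assumptions of Theorem
\ref{tubes}, as $\ve\to0$,
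\[
-\log P(\cT_\ve(\gamma))\asymp\ve^{-2}+\ve^{2-2/H}.
\]
For a one-parameter subgroup in the layer $k\ge2$ of a Carnot group, the order
is $\ve^{-2(k-1)}$. Such a path is smooth, but its energy is infinite.
\end{example}

\begin{example}
Let $dX=V\circ dW+V_0\,dt$ in the plane, with $V$ and $[V,V_0]$ independent on a
compact set $K$. This is the setting of \cite{P}, without the assumption that
$\partial_VV$ is parallel to $V$. Then {\bf A2} holds, and so does {\bf A3}.

To see this, take local coordinates with $V=\partial_1$, so that
$\partial_1b_2\neq0$, and let $u$ be the deviation from the integral curve of
$Y_0$ through $z$. By Gronwall's lemma, a point within distance $3r$ of $z$ has
$u_1=O(r)$ and $u_2=O(r^3)$. On $[0,r^2]$ prescribe $u_1(s)$ as the linear
interpolation plus $\mu r\sin(\pi s/r^2)$. For $\mu$ bounded and $r$ small the
energy is bounded, and $u_2(r^2)=(\frac2\pi\mu\,\partial_1b_2(x)+O(1))r^3$. The
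intermediate value theorem provides a bounded $\mu$ which hits the target.
\end{example}

\begin{example}\label{ex:square}
In general the game cannot be replaced by the energy. Take the process
$X_t=(W_t,\int_0^tW_s^2ds)$, studied in \cite{CMP}, with $\gamma=0$ and $T=1$.
Here $\cE_\ve(\gamma)=0$. On the other hand $|x_2|<\ve^4$ on $\cT_\ve(\gamma)$,
so that
\[
P(\cT_\ve(\gamma))\le\PR\Big(\int_0^1W_s^2ds<\ve^4\Big)\le Ce^{-c\ve^{-4}}
\]
and \eqref{eq:low} fails. In the game the adversary increases $x_2$ at each round,
and the controller cannot undo this.
\end{example}

\begin{example}
Theorem \ref{main}(2) fails for general smooth coefficients. The construction is
in the spirit of Kupka's counterexample to Sard's theorem \cite{Ku}. For $j\ge1$
let $t_j=4^{-j}$, $I_j=(t_j,t_j+\ve_j)$ and $H_j=(2^{-j},2^{-j}+\ve_j)$. Choose
$\ve_j<t_j$ so small that, with probability at least $1/2$, $W$ avoids $H_j$
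during $I_j$ for every $j$. Let $f_j$ be smooth, equal to $0$ to the left of
$H_j$, to $1$ to its right, and strictly between $0$ and $1$ on $H_j$. Let
$\chi_j\geq 0$ be smooth, positive exactly on $I_j$, with integral $1$. Consider
$X_t=(t,W_t,F_t,G_t)$, where $F_0=G_0=0$,
\[
\dot F_t=\sum_j\mu_j\chi_j(t)f_j(W_t),\qquad
\dot G_t=\sum_j\mu_j\chi_j(t)\big(f_j-f_j^2\big)(W_t).
\]
Here $0<\mu_{j+1}\le\mu_j/3$, and $\mu_j$ decreases fast enough for the
coefficients to be smooth.

On the event above $G_1=0$ and $F_1=\sum_j\mu_j1_{\{W_{t_j}>\sqrt{t_j}\}}$.
Infinitely many of these digits equal $1$, by Blumenthal's law. A skeleton with
the same endpoint must avoid $H_j$ during $I_j$, and therefore has the same
digits. This is impossible, because a path of finite energy is $o(\sqrt t)$ at
$0$. Hence $\cE(z_0,Z_1)=\infty$ with probability at least $1/2$.
\end{example}

\begin{remark}
Our constants come from compactness. Unlike those of \cite{P}, they are not
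explicit. Those of Theorem \ref{main} depend on $L$ only through Theorem
\ref{scaling}. They are therefore uniform over compact analytic families, such as
all the generators whose coefficients are polynomials of bounded degree and size
on a fixed neighborhood of a compact set $K$.
\end{remark}

\section{Scaling of degenerate generators}\label{sec:scal}

\subsection{Models and charts}

For $w=(s,u)\in\R^{1+k}$ we put $|w|=\max(|s|,|u|)$. We denote by $Q_\lambda(w)$
the open ball of radius $\lambda$ for this norm, and $Q_\lambda=Q_\lambda(0)$.
The value $k=0$ is allowed.

A \emph{model} on an open subset of $\R^{1+k}$ is a triple $\cL=(a,b,\beta)$ of
smooth functions of $(s,u)$, with $a\ge0$ and $|\beta|_a$ bounded. Its generator
is
\[
\cG=\partial_s+\tfrac12\dv(a\nabla)+(b+\beta)\cdot\nabla .
\]
Skeletons, energy, length and distance are defined from $(a,b)$ as before. The
term $\beta$ serves to absorb changes of the reference measure. We set
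$Y_0=\partial_s+b\cdot\nabla$ and $Y_i=\sum_ja_{ij}\partial_j$. The \emph{rank} of
$\cL$ at a point is the dimension spanned there by $Y_0,\dots,Y_k$ and their
iterated brackets. It does not change if we add to these generators the fields
$a\nabla f$ with $f$ smooth. The rank is \emph{full} if it equals $1+k$.

A \emph{chart of scale $r$} for $\cL$, centred at $\Phi(0)$, is an injective
immersion $\Phi(s,u)=(t_0+r^2s,\varphi(s,u))$ into the domain of $\cL$, together
with a model $\tilde\cL$ on the domain of $\Phi$, such that
\[
\tilde\cG(f\circ\Phi)=r^2(\cG f)\circ\Phi,\qquad
\tilde Y_0(f\circ\Phi)=r^2(Y_0f)\circ\Phi
\]
for all smooth $f$. Charts can be composed. If the dimensions agree, every
diffeomorphism of this form is a chart: with $J=|\det D\varphi|$,
\begin{equation}\label{pull}
\tilde a=r^2D\varphi^{-1}aD\varphi^{-T},\quad
\tilde b=D\varphi^{-1}(r^2b-\partial_s\varphi),\quad
\tilde\beta=r^2D\varphi^{-1}\beta+\tfrac12\tilde a\nabla\log J .
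\end{equation}

In all cases $D\varphi\,\tilde a\,D\varphi^T=r^2a\circ\Phi$. Hence $\Phi$ maps
skeletons to skeletons with the same energy, and multiplies lengths by $r$.
Conversely, the equation $D\varphi\,\hat\sigma=r\sigma\circ\Phi$ defines a locally
Lipschitz matrix $\hat\sigma$ with $\hat\sigma\hat\sigma^T=\tilde a$. Solving the
control equation with $\hat\sigma$ and using uniqueness, we see that a skeleton or
a curve of finite length which starts in the image of $\Phi$ can be lifted, until
the lift leaves the domain. In the same way, by uniqueness for the martingale
problem, the diffusion of $\cL$ started in the image is the image of the diffusion
of $\tilde\cL$, until the latter leaves a given compact subset of the domain.

\begin{definition}
A family $\cF$ of models on $Q_4\subset\R^{1+k}$, $0\le k\le n$, is \emph{regular}
if it is compact in $C^\infty(Q_4)$, if $|\beta|_a$ is uniformly bounded, and if
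every member has full rank everywhere and satisfies $\|\sigma\|,|b|\le1/10$.
\end{definition}

In a regular family $|Y_i|_a\le1$ for $i\ge1$, and by compactness H\"ormander's
condition holds uniformly on compact subsets of $Q_4$. By
\cite[Proposition 1.1]{NSW} there are $C_0\ge1$ and $\alpha_0\in(0,1]$ such that,
for every member,
\begin{equation}\label{chow}
d(w,w')\le C_0|w-w'|^{\alpha_0},\qquad w,w'\in Q_3 .
\end{equation}
Also, a curve from $w\in Q_3$ of length less than $\lambda\le1$ stays in
$Q_\lambda(w)$. So a chart of scale $r$ with model in $\cF$ satisfies, for
$w,w'\in Q_3$ and $\lambda\le1$,
\begin{equation}\label{balls}
B(\Phi(w),\lambda r)\subset\Phi(Q_\lambda(w)),\qquad
d(\Phi(w),\Phi(w'))\le C_0r|w-w'|^{\alpha_0}.
\end{equation}

\subsection{Analytic families}

A sequence $(f_j)$ of functions defined near $0$ is \emph{tame} if there are
points $\lambda_j\to\lambda$ of a Euclidean space and a function $F$, analytic near
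$(0,\lambda)$, such that $f_j=F(\cdot,\lambda_j)$ on a fixed neighborhood of $0$
for $j$ large. Its limit is $F(\cdot,\lambda)$. Tameness is preserved by sums,
products and derivatives, by composition with tame maps fixing $0$, by inversion of
tame maps fixing $0$ whose limit is a local diffeomorphism, and by taking local
flows of tame vector fields.

The next lemma is a form of the usual Noetherian argument on Taylor coefficients
(see \cite{DD}, and \cite{St} for a related use).

\begin{lemma}\label{noeth}
Let $(f_j)$ be tame, with no $f_j$ vanishing identically near $0$. There are
$m_j>0$ such that a subsequence of $(f_j/m_j)$ is tame and has a non-zero limit.
If $d_j>0$ and $f_j/d_j$ is uniformly bounded near $0$, then a subsequence of
$(f_j/d_j)$ is tame.
\end{lemma}

\begin{proof}
Write $F(w,\cdot)=\sum_\nu c_\nu w^\nu$. Let $\mathcal O$ be the ring of analytic
germs at $(0,\lambda)$, and $\mathfrak m$ its maximal ideal. Since $\mathcal O$ is
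Noetherian, the ideal $\mathcal I$ generated by all the $c_\nu$ is generated by
those with $|\nu|\le p$, for some $p$. By Krull's intersection theorem,
$F\in\bigcap_l(\mathcal I+\mathfrak m^l)=\mathcal I$. Thus
$F=\sum_{|\nu|\le p}c_\nu F_\nu$ with $F_\nu\in\mathcal O$.

Put $m_j=\max_{|\nu|\le p}|c_\nu(\lambda_j)|$, which is positive for $j$ large.
Along a subsequence the numbers $c_\nu(\lambda_j)/m_j$ converge. Taking them as
additional parameters, we see that $f_j/m_j$ is tame. Its limit has a Taylor
coefficient of modulus $1$. Finally, if $f_j/d_j$ is bounded then so is $m_j/d_j$,
which we take as one more parameter.
\end{proof}

Let $q$ be a positive integer. A \emph{$q$-chart} is a chart of scale $1$, centred
at $0$ and defined on $Q_{1/q}\subset\R^{1+k}$, such that:
\begin{itemize}
\item the derivatives of order $m\ge0$ of $\Phi,\tilde a,\tilde b,\tilde\beta$ are
bounded by $q^{m+1}m!$, and so are those of $\log(J/J(0))$ when the dimensions
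agree;
\item $|\tilde\beta|_{\tilde a}\le q$;
\item some $1+k$ brackets of $\tilde Y_0,\dots,\tilde Y_k$, of length at most $q$,
have a determinant of modulus at least $1/q$ on $Q_{1/q}$.
\end{itemize}
A $q$-chart restricts to a $q'$-chart for every $q'\ge q$.

\begin{proposition}\label{core}
Let $\cM$ be a family of models on a fixed neighborhood of $0\in\R^{1+n}$, with
$|\beta|_a$ uniformly bounded. If every sequence in $\cM$ has a tame subsequence,
there is $q$ such that every member of $\cM$ has a $q$-chart.
\end{proposition}

\begin{proof}
Otherwise there is a tame sequence $(\cL_j)$ such that $\cL_j$ has no $j$-chart.
We pass to subsequences and shrink the neighborhood of $0$ finitely many times,
without further mention. We construct tame charts of scale $1$, centred at $0$,
whose models are tame, have $|\beta|_a$ uniformly bounded, and have a limit of
full rank at $0$. When the dimensions agree, the Jacobian will be a positive
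constant times a tame function whose limit is positive at $0$. By Cauchy's
estimates these are $q$-charts for a fixed $q$ and all large $j$, which is a
contradiction.

Let $1+k$ be the rank at $0$ of the limit of $\cL_j$. If $k=n$ there is nothing to
do. If $k<n$, we find charts after which the rank of the limit is either full or
larger than $1+k$. Repeating this at most $n$ times concludes the proof. We drop
the index $j$ from the coefficients.

\smallskip\noindent
STEP 1 (Exponential coordinates): Among $Y_1,\dots,Y_n$ and the iterated brackets
of $Y_0,\dots,Y_n$, choose $V_1,\dots,V_k$ whose limits are independent at $0$.
They have no component along $\partial_s$. Let $E:\R^{n-k}\to\R^n$ be a linear map
onto a complement of the span of these $k$ limit vectors. The maps
\[
(s,x,y)\longmapsto e^{sY_0}e^{x_1V_1}\cdots e^{x_kV_k}(0,Ey)
\]
are tame, and their limit is a local diffeomorphism. By \eqref{pull} the new
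models are tame, with $|\beta|_a$ bounded. In these coordinates
\begin{equation}\label{straight}
Y_0=\partial_s,\qquad V_l=\partial_{x_l}\ \text{ on }\ \{s=x_1=\dots=x_{l-1}=0\}.
\end{equation}
In particular $b=0$. Each $V_l$ is an iterated bracket of $Y_0$ and of fields
$a\nabla f$ with $f$ tame, namely with $f$ one of the old coordinates. This
description remains valid after the changes of variables below. We split $a$ into
blocks according to $(x,y)$ and set
\[
g_j(s,x)=\tr a^{yy}(s,x,0)\ge0 .
\]
We may assume that $g_j$ vanishes identically for all $j$ or for none.

\smallskip\noindent
STEP 2 (Restriction): Suppose $g_j\equiv0$. Since $a\ge0$, we have
$|a^{yy}|\le C|y|^2$, and
\[
|e\cdot a^{xy_l}|\le C|y|\,(e\cdot a^{xx}e)^{1/2},\qquad e\in\R^k .
\]
So $a^{yy}$, $a^{xy}$, $\beta^y$ and the $y$-component of $\dv a$ vanish on
$\{y=0\}$. Dividing the last inequality by $|y|$, we also get
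$|\partial_{y_l}a^{xy_l}|_{a^{xx}}\le C$ on $\{y=0\}$. Therefore the inclusion
$(s,x)\mapsto(s,x,0)$ is a chart, with the tame model
\[
\Big(a^{xx},\ 0,\ \beta^x+\tfrac12\sum_l\partial_{y_l}a^{xy_l}\Big)\Big|_{y=0}.
\]
The fields $a\nabla f$ are tangent to $\{y=0\}$ and restrict to
$a^{xx}\nabla_xf$. By \eqref{straight}, the limit model has full rank at $0$.

\smallskip\noindent
STEP 3 (Dilation): Suppose $g_j\not\equiv0$. By Lemma \ref{noeth},
$g_j=\mu_j^2\hat g_j$, where $\mu_j>0$ and $\hat g_j$ is tame with limit
$\hat g\not\equiv0$. The $\mu_j$ are bounded, so we may assume that they converge.
We use the tame charts $(s,x,y)\mapsto(s,x,\mu_jy)$. The new diffusion matrix has
the blocks
\[
a^{xx},\qquad\mu_j^{-1}a^{xy},\qquad\mu_j^{-2}a^{yy},\qquad
\text{evaluated at }(s,x,\mu_jy).
\]
By non-negativity and Taylor's formula,
\[
\tr a^{yy}(s,x,y)\le\tr a^{yy}(s,x,y)+\tr a^{yy}(s,x,-y)\le2g_j(s,x)+C|y|^2 .
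\]
Hence the last block is bounded. The mixed block is then bounded, since the matrix
is non-negative. The new $\beta$ is bounded too, because a linear change of
variables preserves $|\beta|_a$. By Lemma \ref{noeth} the new models are tame.
Consequently the $V_l$ are still tame, and \eqref{straight} still holds.

Nagano's theorem \cite{Na} states that analytic vector fields whose Lie algebra
has rank $m$ at $0$ are all tangent to a submanifold of dimension $m$ through $0$.
Let $\Sigma$ be this submanifold for the new limit model. The field $\partial_s$
and the limits of the $V_l$ are tangent to $\Sigma$. Following
$V_k,\dots,V_1,\partial_s$ from $0$ in this order, we see from \eqref{straight}
that $\Sigma$ contains a neighborhood of $0$ in $\{y=0\}$. If $\dim\Sigma=1+k$,
the two manifolds coincide near $0$. The columns of the limit diffusion matrix are
then tangent to $\{y=0\}$, which contradicts $\hat g\not\equiv0$. So the rank is
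now larger than $1+k$.
\end{proof}

\subsection{The scaling theorem}

\begin{theorem}\label{scaling}
Let $\cM$ be a family of models on a fixed neighborhood of $0\in\R^{1+n}$, with
$|\beta|_a$ uniformly bounded. Suppose one of the following.
\begin{enumerate}
\item[(a)] Every sequence in $\cM$ has a tame subsequence.
\item[(b)] $\cM$ is bounded in $C^\infty$, and there are $\alpha\in(0,1]$ and $C$
such that every member satisfies $d(0,w)\le C|w|^\alpha$ for $|w|\le1/C$.
\end{enumerate}
Then there are $r_*\in(0,1]$ and a regular family $\cF$ such that, for every
$r\le r_*$, every member of $\cM$ has a chart of scale $r$, centred at $0$, with
model in $\cF$. In case (b) these charts have dimension $1+n$, and the functions
$\log(J/J(0))$ are bounded in $C^\infty(Q_4)$.
\end{theorem}

\begin{proof}
The dilation $(s,u)\mapsto(r^2s,ru)$ is a chart of scale $r$. Its model is
\[
\cL^r=(a^r,b^r,\beta^r)=(a,rb,r\beta)(r^2s,ru),
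\]
which we consider on $Q_1$, for $r$ small. In case (a), Proposition \ref{core}
applies to the family of all the $\cL^r$ and gives $q$-charts.

In case (b), fix an integer $M>2n/\alpha$ and let $\Pi$ denote the Taylor
polynomial of degree $M$ at $0$. Then $\cL^r-\Pi\cL^r=O(r^{M+1})$ in every
$C^m(Q_1)$. Put
\[
\cL'=(a',b',\beta')=(\Pi a^r+r^MI,\ \Pi b^r,\ \Pi\beta^r).
\]
For $r$ small we have $a'\ge a^r+\frac12r^MI$ on $Q_1$, and so
$|b'-b^r|_{a'}\le1$ and $|\beta'|_{a'}\le C$. The $\cL'$ are polynomial models of
bounded degree with bounded coefficients. By Proposition \ref{core} each of them
has a $q$-chart $\Phi$, with $q$ fixed. This chart has dimension $1+n$ because
$a'>0$.

We bound its Jacobian from below. By lifting, the image of $\Phi$ contains every
curve from $0$ of $\cL'$-length less than some $c=c(q)\le1$. Since
$|b'-b^r|_{a'}\le1$, it contains every curve from $0$ of $\cL^r$-length less than
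$c/2$. By the assumption on $d$, it contains the points $(0,u)$ with
$|u|<c'r^{1/\alpha}$. As $J$ is comparable to $J(0)$, we get
$J(0)\ge c''r^{n/\alpha}$.

Now regard $\Phi$ as a chart for $\cL^r$. By Cramer's rule
$D\varphi^{-1}=O(1/J(0))$ in every $C^m$. By \eqref{pull}, the models induced by
$\cL^r$ and by $\cL'$ differ by $O(r^{M-2n/\alpha})$ in every $C^m$. So for $r$
small the models induced by the $\cL^r$ are bounded in $C^\infty$, have
$|\tilde\beta|_{\tilde a}$ bounded, and have a determinant of brackets of modulus
at least $1/(2q)$.

In both cases we finally compose with $(s,u)\mapsto(\ve^2s,u/(4q))$, where
$\ve>0$ is small and fixed. This gives charts of scale $\ve r$ on $Q_4$ with
$\|\sigma\|,|b|\le1/10$. The closure $\cF$ of the set of their models is regular.
\end{proof}

We apply the theorem to the translates of $(a,b,0)$ by the points of $K$. Case (a)
corresponds to {\bf A1}, and case (b) to {\bf A2}. We fix the resulting $r_*$ and
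$\cF$. For every $z\in\R\times K$ and $r\le r_*$ we now have a chart
$\Phi_{z,r}$ of scale $r$, centred at $z$, with model in $\cF$. The admissible
choices form a Borel subset of a Polish space. By the Jankov--von Neumann theorem
we may take $(z,r)\mapsto\Phi_{z,r}$ universally measurable, which allows us to
use it at random points and scales.

\section{Short time estimates of the diffusion process}\label{sec:short}

In this section we work with the members of $\cF$. We extend them to $\R^{1+k}$ as
$(\chi^2a,\chi b,\chi\beta)$, where $\chi\in C_c^\infty(Q_4)$, $0\le\chi\le1$ and
$\chi=1$ on $Q_3$. The diffusion of a model is denoted by $\xi_s=(s,U_s)$. It
solves an It\^o equation whose coefficients are Lipschitz, uniformly in $\cF$.

\subsection{Preliminary estimates}

We use the support theorem in the form of \cite{SV2}: for a generator
$\frac12\dv(a\nabla)+b\cdot\nabla$ with $a\ge0$ and $a,b\in C_b^\infty$, possibly
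time dependent, the support of the law is the uniform closure of the solutions of
$\dot u=b+a\psi$ with $\psi$ bounded. This is also the closure of the skeletons.
Indeed, for $\phi$ bounded take $\psi=(\sigma+\ve)^{-1}\phi$ in feedback form, and
use $\|a(\sigma+\ve)^{-1}-\sigma\|\le\ve$ and Gronwall's lemma. Adding $\beta$ to
the drift does not change the set of skeletons.

\begin{lemma}\label{follow}
For all $E,\eta>0$ there is $c>0$ with the following property. Let $\cL\in\cF$,
and let $w(s)$, $0\le s\le s_1$, be a skeleton in $Q_2$ with $w(0)=0$ and energy
at most $E$. If $\xi$ starts at a point of $\overline{Q_c}$ with time in
$[0,s_1]$, then
\[
\PR\big(|\xi_s-w(s)|<\eta\text{ up to time }s_1\big)\ge c .
\]
\end{lemma}

\begin{proof}
Take counterexamples with $c\to0$, and extend their skeletons with zero control.
Along a subsequence the models converge and the controls converge weakly. The
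skeletons then converge uniformly to a skeleton of the limit model. The diffusions
converge in law to the diffusion of the limit model started at $0$. The latter
gives positive probability to the open tube of radius $\eta/2$ around the limit
skeleton. This contradicts the portmanteau theorem.
\end{proof}

\begin{lemma}\label{krener}
Let $\cL\in\cF$, $w\in Q_2$ and $\ve\in(0,1)$. There is a non-empty open set
$G\subset Q_\ve(w)$ such that, for all $(\cL',w')$ near $(\cL,w)$, every point of
$G$ is joined to $w'$ by an $\cL'$-skeleton in $Q_\ve(w)$ of energy at most $1$.
The same holds, with another set $G$, for skeletons going from $w'$ to $G$.
\end{lemma}

\begin{proof}
We use Krener's theorem \cite{Kr}. If a family of smooth fields on $\R^{1+k}$ has
full rank at $w$, there are $F_0,\dots,F_k$ in the family and arbitrarily small
$t_0,\dots,t_k>0$ at which
\[
(t_0,\dots,t_k)\longmapsto e^{t_kF_k}\cdots e^{t_0F_0}(w)
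\]
has an invertible differential. This map depends continuously, in $C^1$, on the
fields and on $w$. So the image of a small neighborhood of $(t_0,\dots,t_k)$
contains a fixed open set $G$ for all nearby data. Apply this to
$Y_0,Y_0+Y_1,\dots,Y_0+Y_k$ for the second claim, and to the opposite fields for
the first. The resulting curves are skeletons of energy at most $\sum t_i$.
\end{proof}

\begin{lemma}\label{gate}
There is $c_1\in(0,1)$ with the following property. Let $\cL\in\cF$, and let $\xi$
start at a point of $Q_{c_1}$ with non-negative time. With probability at least
$c_1$, $\xi$ stays in $Q_2$ up to time $1$ and every point of $Q_{c_1}(\xi_1)$ is
reached from $0$ by a skeleton of energy at most $1$.
\end{lemma}

\begin{proof}
Use the second claim of Lemma \ref{krener} at $w=0$, and continue from $G$ with
zero control. We obtain a point $w^+$ with time $1$ and $c>0$ such that, for all
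models near $\cL$, every point of $Q_{2c}(w^+)$ is reached from $0$ with energy at
most $1$. By compactness $c$ may be taken independent of $\cL$. Now apply Lemma
\ref{follow} to a skeleton from $0$ to $w^+$, with $\eta=\min(c,1)$.
\end{proof}

\subsection{One step of the concatenation}

For $h>0$ small we set
\begin{equation}\label{param}
\eta=h^{2/\alpha_0},\qquad\ell=\eta^4,\qquad
\rho=\Big(\frac{\ell}{2C_0}\Big)^{1/\alpha_0},\qquad\theta=\rho^4 .
\end{equation}
Let $Q_\rho^-$ be the set of points of $Q_\rho$ with negative time. The next
proposition says that a neighborhood of the sample path can be reached from
$Q_\rho^-$ in a stable way, and that with high probability this neighborhood ends
up larger than $Q_\rho$. It will be essential that the probability of failure is
small compared with $1/\log(1/\theta)$.

\begin{proposition}\label{step}
There is $C_1$ such that the following holds for all small $h$. There are
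$\kappa_1=\kappa_1(h)\in(0,1)$ and open sets $\Omega=\Omega(\cL)\subset Q_1$,
where $\cL\mapsto\Omega(\cL)$ is a Borel map on $\cF$ with finitely many values,
such that:
\begin{enumerate}
\item[(1)] For every $w'\in\Omega$ there is $w\in Q_\rho^-$, earlier than $w'$,
such that every point of $Q_{\kappa_1}(w)$ with the same time as $w$ is joined to
$w'$ by a skeleton in $Q_2$ of energy at most $1/\kappa_1$.
\item[(2)] If $\xi_0=0$, then with probability greater than $1-C_1h$,
\begin{equation}\label{good}
\overline{Q_\theta(\xi_s)}\subset\Omega\ \text{ for all }s\in[0,h],
\qquad\text{and}\qquad\overline{Q_\ell(\xi_h)}\subset\Omega .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\cL\in\cF$. Let $O$ be the set of points reached from $Q^-_\rho$ by skeletons
in $Q_2$, of any energy; it includes $Q_\rho^-$. Let $F$ be the closure of $O$ in
$Q_2$. By continuous dependence on the initial point, a skeleton which starts in
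$F$ stays in $F$ as long as it stays in $Q_2$. By the support theorem the same
holds almost surely for the diffusion. We write $\Delta(w,\lambda)$ for the closed
Euclidean ball of radius $\lambda$ around $w$ in its time slice. In Steps 1 and 2
the constants, and the required smallness of $h$, do not depend on $\cL$.

\smallskip\noindent
STEP 1 (Transport of a ball): Let $\xi$ start at $w=(s_0,u)\in Q_{1/2}$, and
suppose $\Delta(w,\lambda)\subset F$ with $\lambda\le1/2$. We claim that, with
probability at least $1-Ch$,
\begin{equation}\label{transport}
\Delta(\xi_s,\lambda/2)\subset F\qquad\text{for }s_0\le s\le s_0+2h .
\end{equation}
Let $u'+R_s(u')$ be the solution started at $(s_0,u')$, with the same noise for
all $u'$. For $p\ge2$,
\[
\E\sup_s|R_s(u')|^p\le C_ph^{p/2},\qquad
\E\sup_s|R_s(u')-R_s(u'')|^p\le C_ph^{p/2}|u'-u''|^p .
\]
Apply Kolmogorov's criterion with $p>k$, after rescaling the ball to unit size.
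Outside an event of probability $Ch$ we get $|R_s(u)|\le1/2$ and
$|R_s(u')-R_s(u)|\le\lambda/2$, for all $s$ and all $|u'-u|\le\lambda$. All these
solutions then stay in $Q_2$. So they stay in $F$, first for a countable dense set
of $u'$ and then for all $u'$. For $|v|\le\lambda/2$, Brouwer's theorem gives a
fixed point of $u'\mapsto u+v-R_s(u')+R_s(u)$ in the ball. At this point
$u'+R_s(u')=U_s+v$, which proves \eqref{transport}.

\smallskip\noindent
STEP 2 (Growth of the ball): Now let $\xi_0=0$. By Kolmogorov's criterion and
Step 1, outside an event of probability $Ch$ we have, for $s,s'\in[0,2h]$,
\begin{equation}\label{holder}
|U_s-U_{s'}|\le|s-s'|^{1/3},\qquad\Delta(\xi_s,\rho/2)\subset F .
\end{equation}
In particular $\xi$ stays in $Q_{1/2}\cap F$.

By \eqref{chow}, Theorem \ref{scaling}(b) applies, in each dimension, to the
translates of the members of $\cF$ by the points of $Q_1$. We use Lemma \ref{gate}
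for the resulting regular family, at scale $h$, together with \eqref{balls}. This
gives $c_2>0$ such that, starting from any $w=(s,u)\in Q_{1/2}$, with probability
at least $c_2$ every point of $B(\xi_{s+h^2},c_2h)$ is reached from $w$ with energy
at most $1$. These skeletons stay in $Q_2$. By \eqref{chow} and \eqref{param}, this
ball contains $\Delta(\xi_{s+h^2},\eta)$.

We make this trial on each of the $\lfloor1/(2h)\rfloor$ consecutive intervals of
length $h^2$ in $[0,h/2]$, as long as $\xi$ has not left $Q_{1/2}$. Outside an
event of probability $Ch+(1-c_2)^{\lfloor1/(2h)\rfloor}\le C'h$, one of the trials
succeeds. The end $\tau$ of the first successful trial is a stopping time, and
$\Delta(\xi_\tau,\eta)\subset F$ by invariance of $F$. By Step 1 and the Markov
property, outside a further event of probability $Ch$,
\begin{equation}\label{grown}
\Delta(\xi_s,\eta/2)\subset F\qquad\text{for }h/2\le s\le2h .
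\end{equation}

For $h$ small we have $2\ell\le h/2$, $2\ell+(2\ell)^{1/3}\le\eta/2$ and
$2\theta+(2\theta)^{1/3}\le\rho/2$. So \eqref{holder} and \eqref{grown} give
$Q_{2\ell}(\xi_h)\subset F$, and $Q_{2\theta}(\xi_s)\subset F$ for $s\le h$. Here
we use that the points of $Q_{2\theta}(\xi_s)$ with negative time lie in
$Q_\rho^-$. Thus, for a suitable $C_1$, \eqref{good} holds with probability greater
than $1-C_1h$ if $\Omega$ is replaced by $Q_1\cap\operatorname{int}F$.

\smallskip\noindent
STEP 3 (Compactness): The union of the sets in \eqref{good} is compact. By
exhaustion, (2) holds for some open set $\Omega$ which is relatively compact in
$Q_1\cap\operatorname{int}F$. Condition \eqref{good} defines an open set of paths.
Hence (2) holds with the same $\Omega$ for all models near $\cL$.

Let $w'\in\overline\Omega$, and choose $\ve$ with $Q_\ve(w')\subset Q_1\cap F$. The
open set $G$ given by the first claim of Lemma \ref{krener} lies in $F$, so it
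meets $O$. Some control therefore leads from a point $w\in Q_\rho^-$ to $G$ within
$Q_2$. The same control leads to $G$ from all nearby points with the same time as
$w$, and for all nearby models. From $G$ we can reach exactly every point near
$w'$. Covering $\overline\Omega$ with finitely many neighborhoods, we obtain (1)
with one $\kappa_1$ for all models near $\cL$. A finite cover of $\cF$ concludes
the proof.
\end{proof}

\section{Tube estimates of the diffusion process}\label{sec:tube}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with part (1), which holds for every $\kappa$.

\smallskip\noindent
STEP 1 (Lower bound): Let $R\le r_*$, and let $z(\cdot)$ be a skeleton which starts
at $z\in\R\times K$, with energy at most $1$ and duration at most $R^2$. It lifts
to $Q_2$ in the chart $\Phi_{z,R}$. By Lemma \ref{follow} and \eqref{balls}, for
every $\lambda>0$ there is $\lambda'\in(0,\lambda]$, depending only on $\lambda$,
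with the following property. The diffusion started in $S(z,\lambda'R)$ satisfies
$Z_t\in S(z(t),\lambda R)$ for the whole duration with probability at least
$\lambda'$.

Consider a move of the controller, of duration $r^2$, and take $R=r_*r$. Its
skeleton splits into at most $\kappa^{-1}+r_*^{-2}+1$ pieces as above. We choose
the tolerances backwards, starting from $\lambda=\kappa$ for the last piece. By the
Markov property the diffusion follows the whole skeleton within distance $\kappa r$
with probability at least $c=c(\kappa)$. On this event it stays in $D$, and it ends
at a position which the adversary could have chosen. By induction on $N$, from any
position where the controller can finish in $N$ rounds, the diffusion stays in $D$
with probability at least $c^N$.

\smallskip
We turn to part (2). We use the parameters \eqref{param} and put
$m=1+\log_2(1/\theta)$. Since $m=O(\log(1/h))$, we can fix $h$ so small that
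Proposition \ref{step} applies and
\begin{equation}\label{fixh}
C_1h\le\frac1{8m},\qquad4\rho\le h\le\frac12,\qquad\ell\le c_1 .
\end{equation}
We set $\kappa_0=\kappa_1\theta$ and $\bar r=c_*\min(\delta,\sqrt T)$, where the
constant $c_*<r_*$ is chosen in Step 5.

\smallskip\noindent
STEP 2 (Leaving the initial point): Fix $\Lambda>2C_0/c_1$. For $j\ge0$ let
$\varrho_j=\Lambda^{-j}\bar r$, and let $T_j$ be the minimum of $\varrho_j^2$ and
of the exit time of $Z$ from $\Phi_{z_0,\varrho_j}(Q_2)$. By \eqref{balls},
\[
\Phi_{z_0,\varrho_{j+1}}(\overline{Q_2})\subset\Phi_{z_0,\varrho_j}(Q_{c_1}),
\]
so that $T_{j+1}\le T_j$. The event
\[
\Gamma_j=\{T_j=\varrho_j^2,\ \text{ and }\ \cE(z_0,\cdot)\le1
\text{ on }B(Z_{T_j},c_1\varrho_j)\}
\]
is determined at time $T_j$. By Lemma \ref{gate}, its conditional probability given
the past at time $T_{j+1}$ is at least $c_1$. If $j_*$ is the least $j$ for which
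$\Gamma_j$ occurs, then
\begin{equation}\label{jstar}
\PR(j_*\ge j)\le(1-c_1)^j .
\end{equation}

\smallskip\noindent
STEP 3 (The random time grid): For each fixed $j$ we define stopping times $\tau_i$
and scales $r_i$, starting from $\tau_0=\varrho_j^2<T$ and $r_0=\varrho_j$. We stop
at the first index $\nu=\nu_j$ such that $\tau_\nu\ge T$ or $X_{\tau_\nu}\notin K$.

For $i<\nu$, let $\Phi_i$ be the chart of scale $r_i$ centred at $Z_{\tau_i}$, and
let $\Omega_i$ be the set which Proposition \ref{step} attaches to its model. Put
$\xi^i_s=\Phi_i^{-1}(Z_{\tau_i+r_i^2s})$ and
\[
s_i=h\wedge\inf\{s\ge0:\overline{Q_\theta(\xi^i_s)}\not\subset\Omega_i\},\qquad
\tau_{i+1}=\tau_i+r_i^2s_i .
\]
Since \eqref{good} has positive probability, $\overline{Q_\theta}\subset\Omega_i$.
By continuity $s_i>0$, and $Q_\theta(\xi^i_s)\subset\Omega_i$ for all $s\le s_i$.
We call step $i$ \emph{good} if $s_i=h$ and \eqref{good} holds for $\xi^i$, and
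\emph{bad} otherwise. We set
\[
r_{i+1}=\min(2r_i,\bar r)\ \text{ after a good step},\qquad
r_{i+1}=\theta r_i\ \text{ after a bad step}.
\]
In both cases \eqref{balls} gives
\begin{equation}\label{nest}
B(Z_{\tau_{i+1}},\ell r_{i+1}/2)\subset\Phi_i(\Omega_i),\qquad
\Phi_i(Q_\rho)\subset B(Z_{\tau_i},\ell r_i/2),
\end{equation}
the second inclusion by the choice of $\rho$.

\smallskip\noindent
STEP 4 (Number of steps): Let $b_M$ be the number of bad steps among the first
$M\wedge\nu$. Given the past, a step is bad with probability at most $1/(8m)$.
Hence $\E\,e^{b_M}\le e^{M/(4m)}$.

Suppose $\nu>M$, so that the first $M$ steps end before time $T$. At most
$n_0=4T/(h\bar r^2)$ of them are good with $r_i>\bar r/2$. Consider the
non-negative quantity $\log_2(\bar r/r_i)$, which starts at $j\log_2\Lambda$. No
good step increases it, a good step with $r_i\le\bar r/2$ decreases it by $1$, and
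a bad step increases it by $m-1$. Therefore
\[
M\le n_0+j\log_2\Lambda+m\,b_M .
\]
If $M\ge2(n_0+j\log_2\Lambda)$ this forces $b_M\ge M/(2m)$, and so
$\PR(\nu_j>M)\le e^{-M/(4m)}$.

We define $\cN=1+\nu_{j_*}$. For $M\ge4n_0$, we sum the last bound over
$j\le M/(4\log_2\Lambda)$ and use \eqref{jstar} for the other values of $j_*$. This
gives $\PR(\cN>M+1)\le Ce^{-M/C}$. Since $n_0\le C(1+T/\delta^2)$, the exponential
moment of $\cN$ follows.

\smallskip\noindent
STEP 5 (The strategy): Suppose that $X$ stays in $K$ on $[0,T]$, and use the grid
with $j=j_*$. Then $\tau_{\nu-1}<T\le\tau_\nu$. We choose points $y_\nu,\dots,y_0$
backwards, starting from $y_\nu=Z_T\in\Phi_{\nu-1}(\Omega_{\nu-1})$. Given
$y_{i+1}\in\Phi_i(\Omega_i)$, Proposition \ref{step}(1) and \eqref{balls} provide
an earlier point $y_i\in\Phi_i(Q_\rho^-)$ such that
\begin{equation}\label{way}
\begin{gathered}
\text{every point of }S(y_i,\kappa_1r_i)\text{ is joined to }y_{i+1}\\
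\text{by a skeleton in }\Phi_i(Q_2)\text{ of energy at most }1/\kappa_1 .
\end{gathered}
\end{equation}
If $i\ge1$, then $y_i\in\Phi_{i-1}(\Omega_{i-1})$ by \eqref{nest}, and we can
continue. At the end $y_0\in B(Z_{\tau_0},c_1r_0)$. Since $\Gamma_{j_*}$ occurs,
$y_0$ is reached from $z_0$ with energy at most $1$. In particular
$\cE(z_0,Z_T)\le\cN/\kappa_1$.

The controller aims at $y_0,y_1,\dots,y_\nu$ in turn. The first round lasts at most
$r_0^2$. The round which ends at $y_{i+1}$ takes place within
$(\tau_i-\rho r_i^2,\tau_{i+1}]$, so it lasts at most $r_i^2$. For
$\kappa\le\kappa_0$ we have $\kappa r_0\le\kappa_1r_0$ and
$\kappa r_i\le\kappa_1r_{i+1}$. Thus the adversary always leaves the controller at
a point where \eqref{way} applies, and time $T$ is reached in $\cN$ rounds.

It remains to check that these moves are allowed in $\cT_\delta(X)$. Let $z$ be a
point, with time $t$, of the skeleton which ends at $y_{i+1}$. Then
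$d(z,Z_{\tau_i})\le2C_0\bar r$. Let $i'$ be the last good step before $i$. We have
$r_i\le2r_{i'}$, so by \eqref{fixh}
\[
\tau_{i+1}\ge t>\tau_i-\rho r_i^2\ge\tau_{i'+1}-hr_{i'}^2=\tau_{i'} .
\]
The steps strictly between $i'$ and $i$ are bad, hence
$r_{i'}+\dots+r_i\le3\bar r$. During step $l$ the process stays within $C_0r_l$ of
$Z_{\tau_l}$. It follows that $d(z,Z_t)\le C\bar r$.

If no good step precedes $i$, then $r_0+\dots+r_i\le2\bar r$, and $Z$ stays within
$2C_0\bar r$ of $z_0$ on $[0,\tau_0]$. So the same bound holds. It also holds for
the first skeleton, whose length is at most $2\bar r$. For $c_*$ small enough we
conclude that $S(z,\kappa\bar r)\subset\cT_\delta(X)$ in all cases.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ldp}]
On $\{X\in A\}$ we have $\cN\ge I_\delta(A)$, and Markov's inequality gives the
first bound in \eqref{eq:ldp}. The second is Theorem \ref{main}(1) for a tube
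which realizes $I_\delta(A)$.

An $L$-skeleton of duration at most $1$ and energy at most $1/\kappa$ is an
$L'$-skeleton of bounded energy. Moreover $d\le Cd'$ when $d'\le1$. So for
$\kappa'$ small, a strategy for $(L,\kappa)$ is a strategy for $(L',\kappa')$ in
the same region. Hence $\PR(X'\in A^\delta)\ge e^{-CI_\delta(A)}$. Combining this
with the first bound in \eqref{eq:ldp} gives \eqref{eq:comp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tubes}]
The lower bound in \eqref{eq:tube} is Theorem \ref{main}(1).

\smallskip\noindent
STEP 1 (Upper bounds): If $Z$ stays in $D_\ve$, then
$\cT_{c\ve}(X)\subset D_{2\ve}$. By Theorem \ref{main}(2),
\begin{equation}\label{u1}
P(D_\ve)\le\exp\big(-N(D_{2\ve})/C+C(1+T/\ve^2)\big).
\end{equation}
For the diffusion started at $x\in K$ and $t\le1$, the variable
$X_t-x-\sigma(x)W_t$ has $L^2$ norm at most $Ct$. The time slices of $D_\ve$ have
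Euclidean diameter at most $C\ve$, and $\tr a(x)\ge c$. So at time $t=M\ve^2$ the
probability of being in such a set is at most $CM^{-1/2}+CM^2\ve^2$. This is less
than $1/2$ if we fix $M$ large and then $\ve_0$ small. By the Markov property,
\begin{equation}\label{u2}
P(D_\ve)\le2e^{-cT/\ve^2}.
\end{equation}
A geometric mean of \eqref{u1} and \eqref{u2}, with a small weight on \eqref{u1},
gives
\[
P(D_\ve)\le C\exp\big(-(N(D_{2\ve})+T/\ve^2)/C\big).
\]
Since $\cE_{2\ve}(\gamma)\le N(D_{2\ve})/\kappa$, this proves \eqref{eq:tube} and
\eqref{eq:up}.

\smallskip\noindent
STEP 2 (A time grid adapted to a skeleton): Let $x(\cdot)$ be a skeleton from $z_0$
in $D_{\ve/2}$, with energy $E$, and let $f=|\dot x-b(x)|_a$. Divide $[0,T]$ into
$n_1=\lceil T/(c\ve)^2\rceil$ equal intervals, with $c$ small, and consider all
their dyadic subintervals. Call such an interval $I$ \emph{heavy} if
$\int_If>|I|^{1/2}$. On a heavy interval the Hardy--Littlewood maximal function
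$f^*$ exceeds $|I|^{-1/2}$. So the number of heavy intervals is
\[
\int_0^T\sum_{I\ni t,\ I\text{ heavy}}|I|^{-1}dt\le2\int(f^*)^2\le CE .
\]

We partition $[0,T]$ from right to left. At the current endpoint we try the longest
dyadic interval which ends there and is at most twice as long as the previous one.
At $T$ we try one of maximal length. We replace the interval by its right half
until it is not heavy, and we accept it.

Each heavy interval is halved at most once, and there are no more doublings than
halvings. If an interval of non-maximal length is accepted with neither a doubling
nor a halving, then the next trial is a doubling, by dyadic alignment. Hence the
partition has at most $C(n_1+E)$ intervals. None of them is heavy, and each is at
most twice as long as the one which follows it in time.

\smallskip\noindent
STEP 3 (Lower bound under {\bf A3}): Take $\kappa\le\min(\kappa_0,1/C_*,1/2)$. The
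controller aims at the points $(t,x(t))$, where $t$ runs through the partition. The
two points at the ends of an interval $I$ are within distance $2|I|^{1/2}$, and the
previous move of the adversary adds at most $|I|^{1/2}$. By {\bf A3} the next
target can be reached with energy at most $C_*$. The skeleton used stays within
distance $C|I|^{1/2}\le Cc\ve$ of $x(\cdot)$. So for $c$ small the move is allowed
in $D_\ve$. Therefore $N(D_\ve)\le C(1+T/\ve^2+E)$, and \eqref{eq:low} follows.
\end{proof}

\section{Density estimates of the diffusion process}\label{sec:dens}

We now assume {\bf A2} with $K=\R^n$. All our charts are diffeomorphisms, so
$(a,b,0)$ itself has full rank. By \eqref{pull} and Theorem \ref{scaling}, each
member of $\cF$ has $\beta=a\nabla g$, with $g$ in a bounded subset of
$C^\infty(Q_4)$. Hence $Y_0+\beta\cdot\nabla,Y_1,\dots,Y_n$ satisfy H\"ormander's
condition on $Q_3$, uniformly in $\cF$.

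We use the theorem of Oleinik and Radkevich \cite[Chapter II, \S6]{OR}. An operator
$\frac12\dv(a\nabla)+Y+\mu$ with smooth real coefficients and $a\ge0$, where $Y$ is
a vector field and $\mu$ a function, is hypoelliptic if $Y$ and the columns of $a$
satisfy H\"ormander's condition. The constants in its a priori estimates depend
only on finitely many derivatives of the coefficients, on the length of the
brackets and on a lower bound for their determinant. So for open sets
$G'\Subset G\subset Q_3$ we have, uniformly in $\cF$,
\begin{equation}\label{hypo}
\|f\|_{C^m(G')}\le C\|f\|_{L^1(G)}\qquad
\text{if }\cG f=0\text{ or }\cG^*f=0\text{ in }G,
\end{equation}
where $C$ depends on $m$ and on the distance from $G'$ to $\partial G$.

\begin{proof}[Proof of Theorem \ref{density}]
The transition kernel solves $(2\partial_t-L_x-L_y^*)p=0$ for $t>0$, so it is
smooth by the theorem just quoted. By \eqref{balls}, the Jacobian of
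$\Phi_{(0,x),r}$ is comparable on $Q_3$ to $\cV(x,\lambda r)$, for each fixed
$\lambda\in(0,1]$. In particular $\cV$ is doubling at small scales.

\smallskip\noindent
(1) \emph{Upper bound.} We have $L^*=\frac12\dv(a\nabla)-b\cdot\nabla-\dv b$. By
the Feynman--Kac formula, $p_t(x,y)$ agrees up to a factor $e^{\pm Ct}$ with the
density $\hat p_t(y,x)$ of the diffusion with coefficients $(a,-b)$. Time reversal
preserves lengths and energies. So this diffusion also satisfies {\bf A2}, with the
same $\cV$.

The function $(s,x')\mapsto p_{t-s}(x',y)$ is annihilated by $\partial_s+L$, and
its integral in $x'$ is bounded. Estimate \eqref{hypo} on $Q_{1/2}$, in the chart
$\Phi_{z,\sqrt t}$, gives $\sup_yp_t(x,y)\le C/\cV(x,\sqrt t)$. Combining this with
Theorem \ref{main}(2) for $T=t/2$ and $\delta=1$, we get
\[
\int p_{t/2}(x,v)^2\,e^{c\,\cE(z,(t/2,v))}dv\le\frac C{\cV(x,\sqrt t)} .
\]
The same argument for $\hat p$ gives
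\[
\int p_{t/2}(v,y)^2\,e^{c\,\cE((t/2,v),z')}dv\le\frac C{\cV(y,\sqrt t)} .
\]
The two energies add up to at least $\cE(z,z')$. We conclude with the
Chapman--Kolmogorov equation and the Cauchy--Schwarz inequality.

\smallskip\noindent
(2) \emph{Lower bound and Harnack inequality.} Here $\eta$ is the constant in the
statement. We use the chart $\Phi$ of scale $2\sqrt{t/\eta}$ centred at $z$. The
skeletons in the hypothesis lift to $Q_1$, and $z'=\Phi(w')$ for a point $w'$ with
time $\eta/4$. By \eqref{balls} there is $\lambda=\lambda(\eta)\in(0,\eta/16)$ such
that every point of $Q_{2\lambda}(w')$ is reached from $0$ by a skeleton in $Q_1$
of energy at most $1/\eta$.

Let $q(s,u)$ be the density of $\xi$ started at $0$ and killed when it leaves
$Q_2$. It solves $\cG^*q=0$ in $Q_2\cap\{s>0\}$, and its integral is at most $2$.
We claim that
\begin{equation}\label{pos}
q\ge c(\eta)\quad\text{on }Q_\lambda(w').
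\end{equation}
Otherwise there are models $\cL_j\to\cL$, points $w_j'$ as above, and points
$w_j\in Q_\lambda(w_j')$ with $w_j\to w$ and $q_j(w_j)\to0$. By \eqref{hypo} we may
assume that $q_j$ converges smoothly to a solution $q\ge0$ of $\cG^*q=0$, with
$q(w)=0$. By the Feynman--Kac formula and the support theorem in reversed time,
$q$ vanishes along every skeleton in $Q_{\lambda/2}(w)$ which ends at $w$. By Lemma
\ref{krener} it vanishes on a non-empty open set $G\subset Q_{\lambda/2}(w)$.

For $j$ large, $G\subset Q_{2\lambda}(w'_j)$. So a fixed point $(s,u)\in G$ is
reached from $0$ by $\cL_j$-skeletons of energy at most $1/\eta$. By Lemma
\ref{follow}, the integral of $q_j(s,\cdot)$ over any fixed small ball around $u$
stays bounded away from $0$. This contradiction proves \eqref{pos}.

Since $p_t(x,y)\ge q(w')/J(w')$, the lower bound follows. Finally, take $C_\eta$ so
large that $\Phi(Q_3)\subset B(z,C_\eta\sqrt t)$, and let $f$ be as in the
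statement. By It\^o's formula, $f(z)\ge\int q(s,u)f(\Phi(s,u))du$ for each
$s\in(0,1)$. We integrate in $s$ and use \eqref{pos} and \eqref{hypo}:
\[
f(z)\ge c\,\|f\circ\Phi\|_{L^1(Q_\lambda(w'))}\ge c'f(z').\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} V. Bally and L. Caramellino. Tubes estimates for diffusion processes
under a local H\"ormander condition of order one. arXiv:1202.4771.

\bibitem{BCP} V. Bally, L. Caramellino and P. Pigato. Diffusions under a local
strong H\"ormander condition. Part II: tube estimates. arXiv:1607.04544.

\bibitem{BFM} V. Bally, B. Fern\'andez and A. Meda. Estimates for the probability
that It\^o processes remain near a path. \emph{Stochastic Process. Appl.} 121, 2011.

\bibitem{BAL} G. Ben Arous and R. L\'eandre. D\'ecroissance exponentielle du noyau
de la chaleur sur la diagonale (II). \emph{Probab. Theory Related Fields} 90, 1991.

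\bibitem{BP} U. Boscain and S. Polidoro. Gaussian estimates for hypoelliptic
operators via optimal control. \emph{Rend. Lincei Mat. Appl.} 18, 2007.

\bibitem{CMP} C. Cinti, S. Menozzi and S. Polidoro. Two-sided bounds for degenerate
processes with densities supported in subsets of $\R^N$. \emph{Potential Anal.} 42,
2015.

\bibitem{DM} F. Delarue and S. Menozzi. Density estimates for a random noise
propagating through a chain of differential equations. \emph{J. Funct. Anal.} 259,
2010.

\bibitem{DD} J. Denef and L. van den Dries. $p$-adic and real subanalytic sets.
\emph{Ann. of Math.} 128, 1988.

\bibitem{FP} C. Fefferman and D. H. Phong. Subelliptic eigenvalue problems. In
\emph{Conference on Harmonic Analysis in Honor of Antoni Zygmund}. Wadsworth, 1983.

\bibitem{FSC} C. Fefferman and A. S\'anchez-Calle. Fundamental solutions for second
order subelliptic operators. \emph{Ann. of Math.} 124, 1986.

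\bibitem{HZZ} Q. Huang, A. Zhang and J. Zimmer. Tube geometry and Onsager--Machlup
functionals for degenerate diffusions with multiplicative noise. arXiv:2612.38833.

\bibitem{Kr} A. J. Krener. A generalization of Chow's theorem and the bang-bang
theorem to nonlinear control problems. \emph{SIAM J. Control} 12, 1974.

\bibitem{KLL} J. Kuelbs, W. V. Li and W. Linde. The Gaussian measure of shifted
balls. \emph{Probab. Theory Related Fields} 98, 1994.

\bibitem{Ku} I. Kupka. Counterexample to the Morse--Sard theorem in the case of
infinite-dimensional manifolds. \emph{Proc. Amer. Math. Soc.} 16, 1965.

\bibitem{KS3} S. Kusuoka and D. Stroock. Applications of the Malliavin calculus III.
\emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 34, 1987.

\bibitem{KS88} S. Kusuoka and D. Stroock. Long time estimates for the heat kernel
associated with a uniformly subelliptic symmetric second order operator.
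\emph{Ann. of Math.} 127, 1988.

\bibitem{Na} T. Nagano. Linear differential systems with singularities and an
application to transitive Lie algebras. \emph{J. Math. Soc. Japan} 18, 1966.

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger. Balls and metrics defined by
vector fields I: Basic properties. \emph{Acta Math.} 155, 1985.

\bibitem{OR} O. A. Oleinik and E. V. Radkevich. \emph{Second Order Equations with
Nonnegative Characteristic Form}. Plenum Press, 1973.

\bibitem{P} P. Pigato. Tube estimates for diffusion processes under a weak
H\"ormander condition. arXiv:1412.4917.

\bibitem{St} B. Street. Coordinates adapted to vector fields III: Real analyticity.
arXiv:1808.04635.

\bibitem{SV1} D. W. Stroock and S. R. S. Varadhan. On the support of diffusion
processes with applications to the strong maximum principle. In \emph{Proc. Sixth
Berkeley Symp. Math. Statist. Probab.}, Vol. III, 333--359, 1972.

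\bibitem{SV2} D. W. Stroock and S. R. S. Varadhan. On degenerate elliptic-parabolic
operators of second order and their associated diffusions. \emph{Comm. Pure Appl.
Math.} 25, 651--713, 1972.

\bibitem{SVb} D. W. Stroock and S. R. S. Varadhan. \emph{Multidimensional Diffusion
Processes}. Springer, 1979.

\end{thebibliography}
\end{document}
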